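\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb R}
\numberwithin{equation}{section}

\begin{document}
\title{Network approximation and uniformization for fractal spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact, doubling, annularly linearly connected metric space is quasisymmetrically equivalent to a geodesic space with a doubling measure and a $p$-Poincar\'e inequality, for any prescribed $p>1$. No symmetry or self-similarity is assumed, and the Hausdorff measure plays no role. In particular, the result applies to every doubling, linearly locally connected $2$-sphere, however fractal. The differentiable structure we obtain is one-dimensional; for the round sphere this answers a question of Kleiner--Schioppa. For $p=2$ we obtain on each such space a diffusion with Gaussian heat kernel bounds. The proof approximates the space by electrical networks with controlled geometry.
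\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{PI space} is a complete metric space with a doubling measure that supports a Poincar\'e inequality. By the work of Heinonen--Koskela \cite{HK} and Cheeger \cite{Ch}, such a space has many rectifiable curves, a theory of Sobolev and harmonic functions, and a differential calculus for Lipschitz functions. A main purpose of uniformizing a metric space is to make tools of this kind available on it. For surfaces of locally finite area this was achieved by Ntalampekos--Romney \cite{NR}. They approximate the surface by polyhedral ones and obtain in the limit a weakly quasiconformal parametrization by a Riemannian surface. The finiteness of area is their source of rectifiable curves, and they point to fractal surfaces as the case that remains.

A fractal surface may contain no rectifiable curves, and in general it has no quasisymmetric parametrization by a smooth surface. We show that it can nevertheless be deformed quasisymmetrically into a PI space, provided it is doubling and quantitatively well connected. The argument does not use planarity, and the result holds in every dimension.

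\subsection{Uniformization by PI spaces}
A metric space $X$ is \emph{linearly connected} if there is $\lambda\geq 3$ such that any two points $x,y$ lie in a continuum of diameter at most $\lambda d(x,y)$. It is \emph{annularly linearly connected} if, in addition, any two points of an annulus $\overline B(x,2s)\setminus B(x,s)$ lie in a continuum contained in $B(x,\lambda s)\setminus B(x,s/\lambda)$. This is a quantitative way of excluding local cut points. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(X,d)$ be a compact, doubling, annularly linearly connected metric space with more than one point, and let $1<p<\infty$. There are a geodesic metric $d'$ and a measure $\mu$ on $X$ with the following properties.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item The identity map $(X,d)\to(X,d')$ is quasisymmetric.
\item The measure $\mu$ is doubling and $(X,d',\mu)$ supports a $p$-Poincar\'e inequality.
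\item There is a $d'$-Lipschitz function $H\colon X\to\R$ such that, for every $d'$-Lipschitz function $u$ and $\mu$-almost every $x$, there is a unique number $Du(x)$ with
\[u(y)=u(x)+Du(x)\,(H(y)-H(x))+o(d'(x,y))\quad\text{as } y\to x.\]
\end{enumerate}
\end{thm}

Conclusion (3) says that the differentiable structure of Cheeger is one-dimensional, whatever the topological dimension of $X$. Doubling and linear connectivity are necessary for (1) and (2). The annular condition cannot be omitted, by Example \ref{ex:vicsek}. The measure cannot in general be made Ahlfors regular, by Example \ref{ex:regular}. Our construction depends on $p$ and leaves the following question open.

\begin{ques}
Do conclusions (1) and (2) of Theorem \ref{thm:main} hold for $p=1$?
\end{ques}

\subsection{Fractal surfaces}
The standard hypotheses in the uniformization of metric spheres are doubling and linear local connectivity. Under these hypotheses Bonk--Kleiner \cite{BK} showed that an Ahlfors $2$-regular sphere is quasisymmetric to the round one. The next statement describes what survives when the assumption on the measure is removed.

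\begin{cor}\label{cor:sphere}
The conclusions of Theorem \ref{thm:main} hold for every doubling, linearly locally connected metric space homeomorphic to $\mathbb S^n$, $n\geq2$.
\end{cor}

This has content even for the round $2$-sphere. Kleiner--Schioppa \cite{KS} constructed PI spaces of analytic dimension one and arbitrary topological dimension, and asked whether this behavior can occur on the plane. David--Eriksson-Bique \cite{DE} showed that a certain fractal surface either gives such an example or violates a conjecture of Kleiner. Corollary \ref{cor:sphere} gives a PI space of analytic dimension one that is quasisymmetric to the round sphere.

\subsection{Groups and diffusions}
If the boundary of a hyperbolic group is connected and has no local cut points, then it is doubling and annularly linearly connected \cite{Mac}. Thus all such boundaries are quasisymmetric to PI spaces. The case $p=2$ has a probabilistic consequence.

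\begin{cor}\label{cor:heat}
Let $X$ be as in Theorem \ref{thm:main} and let $p=2$. Then $X$ carries a $\mu$-symmetric diffusion whose heat kernel satisfies two-sided Gaussian bounds with respect to $d'$ and $\mu$.
\end{cor}

\subsection{Previous uniformization results}
The theorems of Bonk--Kleiner \cite{BK}, Rajala \cite{Raj} and Ntalampekos--Romney \cite{NR} produce Euclidean parametrizations of surfaces of finite area. For spheres arising as boundaries of hyperbolic groups, the corresponding statement is Cannon's conjecture, a proof of which appears in \cite{OAI}. For general fractals, the usual goal has been an \emph{Ahlfors regular} PI space in the quasisymmetry class; see \cite{Kl,BoK,CE,MS}. Such a space need not exist, even under strong symmetry assumptions \cite{AE1,AE2}. Theorem \ref{thm:main} shows that the obstruction lies in Ahlfors regularity alone. The weaker problem of finding a geodesic metric in the quasisymmetry class was solved for trees by Bonk--Meyer \cite{BM}.

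We borrow several ideas. The metric is the oscillation of a harmonic function and the measure is its energy, as in the work of Kigami \cite{Kig} and Kajino--Murugan \cite{KM}. In those papers the diffusion is given in advance, while we build it together with the metric. PI spaces were obtained from systems of graphs by Laakso \cite{Laa} and Cheeger--Kleiner \cite{CK}; there the limit space is the output of the construction, while ours is prescribed. The passage from weights on finite approximations to a metric follows the pattern of \cite{Car}.

\subsection{Network approximation}
We describe the proof. At each scale we approximate $X$ by a graph that can be drawn in $X$ with its vertices and edges well separated. On this graph we place a \emph{network}: a height function together with a flow that runs uphill along every edge. The height difference across an edge is its new length, and length times flow is its mass. The task is to refine the network from one scale to the next so that neighboring edges always have comparable lengths and flows.

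To do so, we draw the old graph inside the new one and extend the height function harmonically, using conductances that decay rapidly away from the drawing. A harmonic function can be almost constant near a point where it varies strongly a short distance away. We rule this out everywhere at once by perturbing the conductances randomly and applying the Lov\'asz local lemma. The outcome is that a bound $K$ on the ratios of neighboring edges improves to $\sqrt K$, so these bounds do not deteriorate. The extension is also close to a step function. This makes it expensive to travel along a level set, and so prevents the limiting metric from collapsing.

\subsection{Outline}
Section \ref{sec:prelim} collects definitions and two lemmas on networks. The graphs are constructed in Section \ref{sec:graphs}. Section \ref{sec:refine} proves the refinement result, Proposition \ref{prop:refine}; the later sections use only its statement. We construct the metric in Section \ref{sec:metric} and the measure in Section \ref{sec:measure}, where we also prove the results stated above. Section \ref{sec:examples} contains two examples.

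\section{Preliminaries}\label{sec:prelim}

\subsection{Metric spaces}
A metric space is \emph{doubling} if each ball can be covered by boundedly many balls of half the radius. A homeomorphism $\varphi$ is \emph{quasisymmetric} if there is a homeomorphism $\Psi$ of $[0,\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d(\varphi x,\varphi y)\le\Psi(t)\,d(\varphi x,\varphi z)$.

From now on $(X,d)$ is as in Theorem \ref{thm:main}, and the \emph{data} are its doubling constant and $\lambda$. Since $X$ is compact and locally connected, we may increase $\lambda$ and use paths in place of continua in the two connectivity conditions. Balls refer to $d$ unless stated otherwise.

\subsection{Poincar\'e inequalities}
A metric space with a doubling measure $\mu$ supports a \emph{$p$-Poincar\'e inequality} if there is $C\ge1$ such that
\begin{equation}\label{eq:PI}
\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\le C\diam(B)\Big(\frac1{\mu(CB)}\int_{CB}g^p\,d\mu\Big)^{1/p}
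\end{equation}
for every ball $B$, integrable function $u$ and upper gradient $g$ of $u$; see \cite{HKST}. Write $\Lip_a u(x)=\lim_{s\to0}\Lip(u|_{B(x,s)})$.

\begin{thm}\label{thm:cited}
Suppose that a compact metric space with a doubling measure satisfies \eqref{eq:PI} for all Lipschitz functions $u$ with $g=\Lip_a u$. Then it supports a $p$-Poincar\'e inequality, and its metric is bi-Lipschitz equivalent to a geodesic metric.
\end{thm}

Indeed, it is enough to test \eqref{eq:PI} on Lipschitz functions and their Lipschitz upper gradients \cite[Thm.~2]{Kei}. For such $u$ there are Lipschitz functions $u_i\to u$ in $L^p$ with $\Lip_a u_i$ converging in $L^p$ to the minimal weak upper gradient of $u$ \cite[Thm.~1.1]{EB}. The last assertion follows from \cite[Thm.~8.3.2]{HKST}.

\subsection{Networks}
Graphs are finite, simple and connected. A \emph{flow} is an antisymmetric function on oriented edges, and a \emph{circulation} is a flow with zero divergence. We identify a path with the unit flow along it.

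A \emph{network} on a graph $G=(V,E)$ is a pair $(H,f)$ as follows. The \emph{height} $H\colon V\to\R$ takes different values at adjacent vertices, and each edge is oriented towards the larger value. The flow $f$ is a unit flow from one vertex, the \emph{source}, to another, the \emph{sink}, and it is positive on every edge. For an edge $e$ from $a$ to $b$ and a vertex $x$ we set
\[\ell(e)=H(b)-H(a),\qquad \mu(e)=f(e)\ell(e),\qquad \delta(x)=\min_{e\ni x}\ell(e).\]
Every vertex other than the sink has an outgoing edge, and every vertex other than the source has an incoming edge. In particular, $H$ is smallest at the source and largest at the sink. The difference of these two values equals $\sum_e\mu(e)$.

\begin{lemm}\label{lem:perturb}
Let $(H,f)$ be a network and $A\geq 4$. Suppose that certain pairs of distinct vertices are declared close, each vertex being close to fewer than $A$ others. Then one can change each value $H(x)$ by at most $\delta(x)/A$ so that all close pairs satisfy
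\[|H(x)-H(y)|\ge A^{-2}\min\{\delta(x),\delta(y)\},\]
where $\delta$ refers to the original network. The values on any set of vertices whose close pairs already satisfy this inequality may be kept fixed.
\end{lemm}

\begin{proof}
Choose the remaining values one at a time. For $H(x)$ we have an interval of length $2\delta(x)/A$, and each close vertex excludes an interval of length at most $2\delta(x)/A^2$.
\end{proof}

This operation gives a network with the same flow, and it changes each $\ell(e)$ by a factor between $1-2/A$ and $1+2/A$.

\subsection{Random conductances}
We refer to \cite{LP} for electrical networks. Given positive conductances $c(g)$ on the edges of a graph, the \emph{current} of a function $U$ is the flow $i(x,y)=c(xy)(U(y)-U(x))$. In a \emph{Dirichlet problem}, $U$ is prescribed on a non-empty set of \emph{pins} and $i$ has zero divergence elsewhere. In a \emph{Neumann problem} there are no pins and the divergence of $i$ is prescribed.

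Identify all pins to one vertex, and pass a unit current between the endpoints of an edge $g$. The absolute value of the resulting current in an edge $h$ is the \emph{transfer current} $Y(g,h)$. We write $c(x)$ for the total conductance at $x$.

\begin{lemm}\label{lem:random}
Consider a Dirichlet or Neumann problem and two distinct edges $g,h$.
\begin{enumerate}[label=\normalfont(\alph*)]
\item Multiply $c(g)$ by a random variable $\xi$ uniformly distributed in $[1,2]$. For $t>0$, the current of the solution satisfies $|i(h)|\geq t\,Y(g,h)|i(g)|$ with probability at least $1-24t$. Here $Y$ is computed with $\xi=1$.
\item Suppose that $g$ and $h$ meet at a vertex $x$ that is not a pin and lie on a simple cycle of length $q$. If $c(x)\le Mc(g')$ for each edge $g'$ of the cycle that does not join two pins, then $Y(g,h)\ge(1+M)^{-q}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $g=xv$. If both endpoints are pins, then $Y=0$ and (a) is trivial. Otherwise let $\phi$ be the function on the identified graph with $\phi(x)=0$ whose current is a unit flow from $x$ to $v$. Then $0\le\phi\le\phi(v)\le1/c(g)$.

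For (a), let $U_\xi$ be the solution and $\Delta_\xi=U_\xi(v)-U_\xi(x)$. Comparing divergences gives $U_\xi=U_1-(\xi-1)c(g)\Delta_\xi\,\phi$ up to a constant. Thus $\Delta_1=\Delta_\xi\,(1+(\xi-1)c(g)\phi(v))$, and we may assume $\Delta_1\ne0$. For a suitable orientation of $h$, the ratio $Q(\xi)=i_\xi(h)/(c(g)\Delta_\xi)$ equals
\[Q(\xi)=Q(1)+(\xi-1)\big(c(g)\phi(v)Q(1)-Y\big).\]
So $Q$ is affine and $Y\le|Q(1)|+|Q'|\le3\max_{[1,2]}|Q|$. If the claimed inequality fails, then $|Q(\xi)|<2tY\le6t\max|Q|$. For an affine function this happens on a set of measure at most $24t$.

For (b), let $z,z'\neq x$ be adjacent with $\phi(z')>\phi(z)=s$. The set $\{\phi\le s\}\setminus\{x\}$ does not contain $v$, so the current that leaves it upwards equals the current that it receives from $x$. The latter is at most $c(x)s$. Hence $c(zz')(\phi(z')-\phi(z))\le c(x)\phi(z)$. Let $h=xy$ and apply this along the cycle from $y$ to $v$. We get $\phi(v)\le(1+M)^{q-2}\phi(y)$. Since $\phi(v)\ge1/c(x)$ and $Y=c(h)\phi(y)$, the claim follows.
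\end{proof}

We also use the Lov\'asz local lemma \cite[Chap.~5]{AS} in the following form. Consider finitely many events of probability at most $\varepsilon$, each determined by a subset of a family of independent random variables. If each subset meets at most $n\geq1$ others and $4\varepsilon n\le1$, then with positive probability none of the events occurs.

\section{Approximation by graphs}\label{sec:graphs}

This section is the only place where the annular condition is used. Property (G4) below says that the graph is a fat minor of $X$ in the sense of \cite{GP}.

\begin{prop}\label{prop:graph}
There are an integer $L\ge3$ and $\sigma\in(0,1)$, depending only on the data, such that for each $0<r\le\sigma\diam X$ there is a graph $G(r)=(V,E)$ with the following properties.
\begin{enumerate}[label=\normalfont(G\arabic*)]
\item $V$ is an $r$-separated subset of $X$, and each point of $X$ is at distance less than $Lr$ from $V$. Adjacent vertices are at distance at most $Lr$, and degrees are at most $L$.
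\item Any two distinct vertices $a,b$ are joined by an edge path in $B(a,Ld(a,b))$.
\item $G(r)$ is $2$-connected, and any two edges with a common vertex lie on a simple cycle of length at most $L$.
\item There are continua $X_a\ni a$, $a\in V$, and $X_e$, $e\in E$, of diameter at most $Lr$, such that $X_e$ meets $X_a$ whenever $a\in e$. Any other two of these continua are at distance at least $\sigma r$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Avoiding finitely many points.} Let $\gamma$ be a path whose endpoints are at distance at least $s$ from $p_1,\dots,p_n$, and set $s_i=(10\lambda^2)^{-i}s$. For $i=1,\dots,n$ in turn, replace the part of the current path between its first and last visits to $\overline B(p_i,s_i)$ by a path in $B(p_i,\lambda s_i)\setminus B(p_i,s_i/\lambda)$. The new part lies within $2\lambda s_i$ of the previous path. The final path therefore lies within $s$ of $\gamma$ and at distance at least $s_n/(2\lambda)$ from every $p_i$.

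\smallskip\noindent
\emph{Step 2: Islands and links.} Let $W$ be a maximal $r$-separated set. For $a\in W$, the initial \emph{island} $X_a$ is the closure of the union of all paths from $a$ of diameter at most $r/4$. It contains $B(a,r/(4\lambda))$. We enlarge the islands and join them by small continua called \emph{links}.

A \emph{task} is a pair $(a,b)$ in $W$ with $0<d(a,b)\le3r$, and its \emph{region} is $B(a,5\lambda r)$. Color the tasks with $J$ colors so that regions of equal color are at distance at least $r$. Let $n$ bound the number of points of $W$ in a ball of radius $20\lambda Jr$. We treat the colors in order and spend $n$ rounds on each. In a round, each task of the current color creates at most one link, inside its region. Each link will contain a \emph{base point} at distance at least $r/(4\lambda)$ from $W$.

The number of links in a region is bounded in terms of the data. By Step 1 there is $\varepsilon_0\le 1/(4\lambda)$, depending only on the data, such that at any stage the two points of a task can be joined by a path in $B(a,4\lambda r)$ at distance at least $\varepsilon_0r$ from all base points. Put $\varepsilon_i=(10\lambda)^{-i}\varepsilon_0$. We maintain the following after round $i$: links have diameter at most $\varepsilon_0r/10$, and any two islands or links are at distance at least $\varepsilon_ir$, except for a link and the two islands that it joins.

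In round $i$, consider a task $(a,b)$ of the current color. Let $\mathcal S$ be the set of islands connected to $X_a$ through links created for this task. If $X_b\in\mathcal S$, do nothing. Otherwise take a path from $a$ to $b$ as above. Let $y$ be its last point within $\varepsilon_ir$ of an island $X_c\in\mathcal S$. Let $z$ be the first later point within $\varepsilon_ir$ of an island $X_{c'}\notin\mathcal S$. Add to $X_c$ the subpath from $y$ to $z$ and a path of diameter at most $\lambda\varepsilon_ir$ from $y$ to $X_c$. The new link is a path of diameter at most $\lambda\varepsilon_ir$ from the base point $z$ to $X_{c'}$.

The subpath is at distance at least $\varepsilon_ir$ from all old islands. Each of the two short paths is close to one old island, and hence far from the others. All three are at distance at least $\varepsilon_0r/2$ from the old links. Thus the separation is maintained. Moreover, $z$ lies outside the old islands, so it is a valid base point.

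While one color is treated, an island grows only inside regions that it already meets. Hence $X_a\subset B(a,11\lambda Jr)$ throughout, and at most $n$ islands meet any region. Each round adds an island to $\mathcal S$, so after $n$ rounds $X_b\in\mathcal S$.

Let $G_0$ be the graph on $W$ whose edges are the pairs joined by a link, keeping one link for each pair. It satisfies (G1) and (G4). The two points of a task are joined by at most $n$ edges. Consequently, every path in $X$ between points of $W$ is followed within distance $Cr$ by an edge path, where $C$ depends only on the data.

\smallskip\noindent
\emph{Step 3: Removing cut vertices.} By the annular condition and the last statement, there are constants $C_1<C_2$ with the following property. Adjacent vertices are at distance at most $C_1r$, and for $v\in W$ any two vertices of $\overline B(v,2C_1r)\setminus B(v,C_1r)$ are joined in $G_0-v$ inside $B(v,C_2r)$. If $\sigma$ is small, then $G_0-v$ has exactly one component not contained in $B(v,C_1r)$. Call it large.

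In the tree of blocks and cut vertices of $G_0$, let each cut vertex point towards its large component. Following these directions, we reach a block $G$ towards which all of its cut vertices point. Every vertex outside $G$ is within $C_1r$ of a vertex of $G$, and simple paths between vertices of $G$ stay in $G$. This gives (G1), (G2) and (G4) for $G$. For small $\sigma$ the block has at least three vertices, so it is $2$-connected. Two neighbors of $v$ in $G$ lie in the large component of $G_0-v$, so they are joined by a simple path in $G_0-v$ inside $B(v,C_2r)$. Its length is bounded by the doubling property. This proves (G3).
\end{proof}

We note two consequences of (G1) and (G2). Vertices at distance at most $sr$ have graph distance bounded in terms of $s$ and the data. Also, for each continuum $Y\subset X$, the vertices within $Lr$ of $Y$ are contained in a connected subgraph that lies within $4L^2r$ of $Y$.

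\section{Refinement of networks}\label{sec:refine}

Fix a parameter $D\geq 4L$. A network on $G(r)$ is \emph{$K$-regular} if
\begin{itemize}
\item $\ell(g)\le K\ell(h)$ and $f(g)\le Kf(h)$ whenever $g,h$ have a common vertex, and
\item $|H(x)-H(y)|\ge K^{-1}\min\{\delta(x),\delta(y)\}$ whenever $0<d(x,y)\le Dr$.
\end{itemize}

\begin{prop}\label{prop:refine}
There are integers $\kappa$, $R\ge1000L/\sigma$ and $N\geq L$, depending only on the data, such that the following holds for all $A$ that are sufficiently large in terms of the data and $D$. Put $\eta=N/A$.

Let $(H,f)$ be an $A^\kappa$-regular network on $G=G(r)$. Then there is an $A^{\kappa/2}$-regular network $(H',f')$ on $G'=G(r/R)$, with a \emph{root} $a'$ for each vertex $a$ of $G$ and a \emph{bridge} $e'$ for each edge $e$ of $G$, such that the following hold.
\begin{enumerate}[label=\normalfont(\roman*)]
\item The root $a'$ is a vertex of $G'$ with $d(a,a')\le Lr/R$ and $H'(a')=H(a)$. The new source and sink are the roots of the old ones. The bridge $e'$ is an edge of $G'$ with a distinguished endpoint $x_e$, the \emph{marker} of $e$. It lies within $3Lr$ of both endpoints of $e$, and the markers are $\sigma r/2$-separated.
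\item The ratios $f'(e')/f(e)$ and $\ell'(e')/\ell(e)$ lie in $[1-\eta,1+\eta]$. If an edge $g$ of $G'$ is not a bridge and $x_e$ is a marker nearest to $g$, then $\mu'(g)\le\eta\mu(e)$.
\item For each edge $e$ from $a$ to $b$ there is a simple path $\Pi_e$ from $a'$ to $b'$, with at most $N$ edges, that traverses $e'$ in the positive direction. Its other edges $g$ satisfy $\ell'(g)\le\eta\ell(e)$ and $f'(g)\ge f(e)/N$. The flow $f'-\sum_ef(e)\Pi_e$ is a sum of circulations $\zeta$, each supported in a connected set of at most $N$ edges, with $\sum_\zeta|\zeta(g)|\le Nf'(g)$ for all $g$.
\item For a vertex $x$ of $G'$, let $I_x$ be the smallest interval containing the values of $H$ at the vertices of $G$ in $B(x,Nr)$. Then $H'(x)\in I_x$, and $|H'(x)-H(a)|\le\eta|I_x|$ for one of these vertices $a$.
\end{enumerate}
\end{prop}

The order in which constants are chosen matters. In this section, $C$ denotes constants determined by $L$, $\sigma$ and the doubling constant, before any other choice is made. We then choose $\kappa$, a large integer $m$, and $R$, in this order, each sufficiently large in terms of the preceding ones. The letter $N$ denotes constants that may also depend on $\kappa,m,R$, but not on $A$ or $D$. Finally, $A$ is larger than all of these.

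We put $K=A^\kappa$ and $r'=r/R$, and write $\rho$ for the graph distance in $G'$. Suppose that vertices $x,y$ of $G'$ lie within $Cr$ of vertices $a,b$ of $G$. Cutting a geodesic from $x$ to $y$ into pieces of $R$ edges shows that
\begin{equation}\label{eq:coarse}
\text{the graph distance from $a$ to $b$ in $G$ is at most } C(1+\rho(x,y)/R).
\end{equation}

\subsection{The skeleton}
We first draw $G$ inside $G'$. Near each vertex we thicken the drawing, so that the flow can pass gradually between the very different values it may have on the incident edges.

\begin{lemm}\label{lem:skeleton}
There are a connected subgraph $\Sigma\subset G'$, a network $(H_0,f_0)$ on $\Sigma$, and a number $\Theta=A^C$ with the following properties.
\begin{enumerate}[label=\normalfont(\alph*)]
\item Conclusions {\rm(i)}, {\rm(iii)} and the first part of {\rm(ii)} hold for $(H_0,f_0)$. Also $\delta_0(a')\le NA^{-m/2}\delta(a)$.
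\item For each vertex $y$ of $\Sigma$, the value $H_0(y)$ lies between the values of $H$ at two vertices within $Cr$ of $y$. It differs by at most $N\ell(e)/A$ from $H(a)$, for some vertex $a$ within $Cr$ of $y$ and some edge $e\ni a$.
\item For each edge $g$ of $\Sigma$ that is not a bridge there is an edge $e$ of $G$ such that either $\rho(g,x_e)\le2m$ and $\mu_0(g)\le N\mu(e)/A$, or $x_e$ is within $Cr$ of $g$ and $\mu_0(g)\le A^{-m/3}\mu(e)$.
\item Distinct vertices $y,y'$ of $\Sigma$ with $\rho(y,y')=j$ are joined in $\Sigma$ by a path with at most $Nj$ edges, such that each of $\ell_0$ and $f_0$ varies by a factor of at most $\Theta^j$ over the edges of $\Sigma$ that meet the path.
\item If $0<\rho(y,y')\le L$, then $|H_0(y)-H_0(y')|\ge\Theta^{-C}\delta_0(y)$.
\end{enumerate}
\end{lemm}

\begin{proof}
\emph{Step 1: The drawing.} For each vertex $a$ choose a connected set $T_a^0$ in $G'$ that lies within $Cr'$ of $X_a$ and contains all vertices within $Lr'$ of $X_a$. Let $a'\in T_a^0$ be a vertex nearest to $a$. For an edge $e$ from $a$ to $b$, choose a path from $T_a^0$ to $T_b^0$ within $Cr'$ of $X_e$. Follow it until its $\rho$-distance to $T_b^0$ first equals $4m+1$. Let $\gamma_e$ be a geodesic from this point to $T_b^0$. Let $T_a$ be the union of $T_a^0$ and the initial segments belonging to the edges that start at $a$.

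Since $R$ is large compared with $m$, property (G4) shows that $\rho(T_a,T_b)=4m+1$. In particular, the $i$-th vertex of $\gamma_e$ is at $\rho$-distance exactly $i$ from $T_a$, and likewise from the other end. Moreover, $\gamma_e$ is at distance at least $\sigma r/2$ from the other geodesics $\gamma_{\tilde e}$ and from $T_c$ for $c\notin e$. The same bound holds for $T_a$ and $T_c$ when $a,c$ are not adjacent. The bridge $e'$ is the middle edge of $\gamma_e$, and $x_e$ is either of its endpoints.

Let $S_a$ be the union of a spanning tree of $T_a$ and, for each $e\ni a$, the first $m$ edges of $\gamma_e$ counted from $T_a$. We call these paths \emph{arms}. For each pair of edges of $S_a$ with a common vertex $v$, choose a cycle as in (G3), and say that it is attached at $v$. Let $\widehat S_a$ be the union of these cycles. Let $Z_a$ be the union of those attached within $\rho$-distance $4L$ of $T_a$. We fix $N_0\geq L$, depending only on the data and $R$, that bounds the number of edges of each $\widehat S_a$ and the $\rho$-distance from any vertex of $G'$ to the set of roots.

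Two $2$-connected graphs with a common edge have a $2$-connected union, and in a $2$-connected graph any two edges lie on a simple cycle. Hence any two edges of $Z_a$ lie on a simple cycle in $Z_a$. Consider next two adjacent edges of $\widehat S_a$, not both in $Z_a$. They belong to cycles attached to the same arm, at points at most $L$ apart. So they lie on a simple cycle in $\widehat S_a$ of length at most $C$.

For $e\ni a$, the \emph{terminal} $p_{a,e}$ is the vertex of $\gamma_e\cap\widehat S_a$ farthest from $T_a$. Its distance from $T_a$ lies between $m$ and $m+L$. The \emph{thin path} of $e$ is the part of $\gamma_e$ between its two terminals. The skeleton $\Sigma$ is the union of the pairwise disjoint graphs $\widehat S_a$ and the thin paths.

\smallskip\noindent
\emph{Step 2: The flow.} On the thin path of $e$ put $f_0=f(e)$, in the direction of $e$. Give each edge $g$ of $\widehat S_a$ the conductance
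\[\xi_g\,A^{-\max\{\rho(g,T_a)-5L,\,0\}},\]
where the $\xi_g$ are independent and uniform in $[1,2]$. On $\widehat S_a$ let $f_0$ be the sum, over $e\ni a$, of the currents of strength $f(e)$ from $a'$ to $p_{a,e}$ if $e$ starts at $a$, and from $p_{a,e}$ to $a'$ if $e$ ends at $a$. Then $f_0$ is a unit flow on $\Sigma$ between the roots of the source and the sink.

Apply Lemma \ref{lem:random} with $t=1/(100N_0^2)$ to all ordered pairs of adjacent edges of $\widehat S_a$, using the cycles from Step 1. By a union bound, we can fix the $\xi_g$ so that $|f_0|$ has ratio at most $A^C$ on adjacent edges of $\widehat S_a$, and ratio at most $N$ on any two edges of $Z_a$. In particular, $f_0$ vanishes on no edge. We orient the edges so that $f_0>0$.

Let $Y_e$ be the set of vertices of $\widehat S_a$ that are within $\rho$-distance $L$ of $\gamma_e$ and at $\rho$-distance more than $L$ from $T_a$. It contains $p_{a,e}$, but no other terminal and no root. The edges of $\widehat S_a$ leaving $Y_e$ belong to $Z_a$ and carry a net flow $f(e)$. Hence $f_0\ge f(e)/N$ on $Z_a$. Consider the component of $p_{a,e}$ in the subgraph of $\widehat S_a$ where $f_0\ge f(e)/N_0$. It meets $Z_a$, since otherwise the edges leaving it could not carry the net flow $f(e)$. So $p_{a,e}$ is joined to $a'$ by a path on which $f_0\ge f(e)/N$. Two such paths and the thin path form $\Pi_e$.

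The flow $f_0-\sum f(e)\Pi_e$ is a sum of circulations, one on each $\widehat S_a$, and it is bounded by $Nf_0$. Each edge of $\widehat S_a\setminus Z_a$ is within $C$ steps in $\widehat S_a$ of one of the paths $\Pi_e$. Therefore
\begin{equation}\label{eq:frange}
A^{-C}K^{-1}f(e)\le f_0\le LKf(e)\quad\text{on }\widehat S_a,\text{ for each }e\ni a.
\end{equation}

We claim that $f_0\le2f(e)$ on the edges of $\widehat S_a$ at $p_{a,e}$. For $\tilde e\neq e$, the unit current from $a'$ to $p_{a,\tilde e}$ is at most $1$ on each edge. Its potential therefore oscillates by at most $N_0$ on $Z_a$, and by the maximum principle also on $Z_a\cup Y_e$. The edges at $p_{a,e}$ have conductance at most $2A^{7L-m}$. Thus the currents belonging to the edges $\tilde e\ne e$ contribute at most $NKA^{7L-m}f(e)\le f(e)$, which proves the claim. One of the edges of $\widehat S_a$ at $p_{a,e}$ carries at least $f(e)/L$. We conclude that $f_0$ has ratio at most $A^C$ on any two adjacent edges of $\Sigma$.

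\smallskip\noindent
\emph{Step 3: The height.} The orientation of $\widehat S_a$ comes from a potential. So there is an integer-valued function $\iota$ on its vertices that increases along each edge, with $\iota(a')=0$ and $|\iota|\le N_0$. On $\widehat S_a$ set
\[H_0=H(a)+\delta_a\iota,\qquad\text{where }\delta_a=A^{-m/2}\delta(a).\]
On the thin path of $e$, give the $i$-th edge from the bridge on the side of $a$ the increment $\max\{A^{-i}\ell(e),\delta_a\}$. The next to a terminal this equals $\delta_a$, since $m$ is large compared with $\kappa$. The bridge receives the remaining increment, which is $\ell(e)(1+O(N/A))$. Adjacent edges of $\Sigma$ have ratio of increments at most $A^2$.

Now apply Lemma \ref{lem:perturb} to the pairs with $\rho\le L$, keeping the roots fixed. This affects the preceding estimates only by factors $1+O(1/A)$. Properties (a) and (c) follow from the formulas and \eqref{eq:frange}. So does (b), once we recall that a vertex other than the sink has a higher neighbor and that $H_0$ is largest at the sink, and symmetrically for the source.

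\smallskip\noindent
\emph{Step 4: Proof of {\rm(d)} and {\rm(e)}.} Suppose first that $j\le m$. Each of $y,y'$ is within $L$ steps in $\Sigma$ of a vertex on some $S_a$ or some thin path. By Step 1, these two vertices lie on the same $T_a$, or on the same $\gamma_e$, or one lies on $T_a$ and the other on some $\gamma_e$ within $j+2L$ steps of $T_a$. We can follow $\gamma_e$ inside $\Sigma$, with a detour of at most $2L$ edges at each terminal. So $y$ and $y'$ are joined by a path with at most $Cj$ edges apart from one stretch in some $Z_a$. Along it, $\ell_0$ and $f_0$ vary by at most $NA^{Cj}$.

If $j>m$, then by \eqref{eq:coarse} we can join $y$ and $y'$ through the parts of $\Sigma$ that correspond to a path in $G$ of length at most $Cj/m$. There $\ell_0$ and $f_0$ vary by at most $A^{C+m}K^{Cj/m}$, which is at most $A^{Cj}$ because $\kappa\le m$. This proves (d). Property (e) follows from (d) and the perturbation in Step 3.
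\end{proof}

\subsection{Harmonic extension}
We call the vertices of $\Sigma$ \emph{pins}. All other vertices, and all edges not in $\Sigma$, are \emph{free}. The \emph{depth} of a vertex is $j(x)=\rho(x,\Sigma)\le N_0$. For each free vertex choose a neighbor of smaller depth, its \emph{parent}. The edges to parents are \emph{tree edges}, and the other free edges are \emph{cross edges}. The tree edges lead from $x$ to a pin $\pi(x)$. For a pin $y$, let $f_0(y)$ be the least value of $f_0$ on the edges of $\Sigma$ at $y$.

\begin{lemm}\label{lem:extend}
There is a network $(U,f')$ on $G'$ with $U=H_0$ on $\Sigma$ such that the following hold. We write $\ell_U,\mu_U,\delta_U$ for its associated quantities.
\begin{enumerate}[label=\normalfont(\alph*)]
\item On adjacent edges, $\ell_U$ and $f'$ have ratios at most $\Theta^C$.
\item On $\Sigma$ we have $|f'/f_0-1|\le1/A$, and $f'-f_0$ is a sum of circulations as in {\rm(iii)}.
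\item If $x$ is an endpoint of largest depth of a free edge $g$, then $\mu_U(g)\le\Theta^{-5(j(x)+1)}\delta_0(\pi(x))f_0(\pi(x))$.
\item For each vertex $x$, let $I$ be the smallest interval containing the values of $H_0$ within $\rho$-distance $N$ of $x$. There is $t\in I$ with $|U(x)-t|\le\delta_U(x)/A$ and $|t-H_0(\pi(x))|\le|I|/A$.
\end{enumerate}
\end{lemm}

\begin{proof}
\emph{Step 1: Conductances.} By Lemma \ref{lem:skeleton}(d), the functions $\log\delta_0$ and $\log f_0$ on the pins are $(\log\Theta)$-Lipschitz for $\rho$. Extend them to functions $\log\bar\ell$ and $\log\bar f$ on all vertices with the same Lipschitz constant. Put
\[\Lambda=\Theta^{30},\qquad w(x)=\Lambda^{-2j(x)}\bar f(x)/\bar\ell(x).\]
Give the edge from $x$ to its parent the conductance $w(x)$, and a cross edge $xy$ the conductance $\Lambda^{-1}\min\{w(x),w(y)\}$. Multiply these by independent variables $\xi_g$, uniform in $[1,2]$. Let $U$ solve the Dirichlet problem with the values $H_0$ on $\Sigma$, and let $i$ be its current on the free edges.

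At a free vertex $x$, every edge other than the one to the parent has conductance at most $2w(x)/\Lambda$. So the associated random walk moves to the parent with probability at least $1-2L/\Lambda$. Write $\mathcal P$ for its transition operator. Suppose that $\psi>0$ has ratio at most $\Theta^8$ at adjacent vertices, and is at least halved on passing to a parent. Then
\begin{equation}\label{eq:super}
\mathcal P\psi\le\tfrac34\psi\quad\text{at the free vertices.}
\end{equation}

\smallskip\noindent
\emph{Step 2: Upper bounds.} The function $\beta=\Theta^{5(j+1)}\bar\ell$ satisfies these conditions. If $x,y$ are adjacent, then $\rho(\pi(x),\pi(y))\le2j(x)+2$. So Lemma \ref{lem:skeleton}(d) gives $|H_0(\pi(x))-H_0(\pi(y))|\le\beta(x)$. Since $\pi$ takes the same value at a vertex and at its parent, $|(\mathcal P-1)(H_0\circ\pi)|\le\beta/4$. By \eqref{eq:super} and the maximum principle,
\begin{equation}\label{eq:apriori}
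|U-H_0\circ\pi|\le\beta.
\end{equation}
Let $x$ be an endpoint of largest depth of a free edge $g$, and let $j=j(x)$. The conductance of $g$ is at most $2\Lambda^{-(j+1)}\bar f(x)/\bar\ell(x)$. We obtain
\begin{equation}\label{eq:upper}
\ell_U(g)\le\Theta^{12(j+1)}\delta_0(\pi(x)),\qquad|i(g)|\le\Theta^{-17(j+1)}f_0(\pi(x)).
\end{equation}

\smallskip\noindent
\emph{Step 3: Localization.} Let $n\geq 3N_0$ be a multiple of $N_0$ to be fixed in Step 5. For a free vertex $x$, let $U_x$ solve the Dirichlet problem in which the vertices with $\rho(x,\cdot)>n$ are also pinned, with the values $H_0\circ\pi$. The function $\beta\,\Theta^{j+\rho(x,\cdot)-n}$ satisfies \eqref{eq:super}, and by \eqref{eq:apriori} it dominates $|U-U_x|$ on the pins of this problem. Hence it dominates $|U-U_x|$ everywhere. In particular,
\begin{equation}\label{eq:error}
|U-U_x|\le\Theta^{CN_0-n}\bar\ell(x)\quad\text{within $\rho$-distance $3N_0$ of }x.
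\end{equation}

\smallskip\noindent
\emph{Step 4: Choice of the multipliers.} We estimate two kinds of transfer currents in the problem defining $U_x$. First, if $g,h$ are two edges at $x$, then $Y(g,h)\ge\Theta^{-C}$ by (G3) and Lemma \ref{lem:random}(b).

Second, let $h$ be the edge from $x$ to its parent, and let $S$ be the set of vertices whose path to the pins uses $h$. Let $g$ be a cross edge with exactly one endpoint in $S$. We claim that $Y(g,h)\ge1/2$. A unit current is at most $1$ on each edge. The potential difference across a cross edge $\tilde g$ that meets $S$ is a sum of differences along at most $2N_0$ tree edges. Each of these has conductance at least $\Lambda c(\tilde g)/2$. So $\tilde g$ carries a current of at most $4N_0/\Lambda$. The net current leaving $S$ is $\pm1$, and it passes through $h$ and at most $N$ cross edges. The claim follows.

Let $\mathcal E_x$ be the event that the current $i_x$ of $U_x$ violates
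\[|i_x(h)|\ge t\,Y(g,h)|i_x(g)|\]
for some pair of one of these two kinds. By Lemma \ref{lem:random}(a) it has probability at most $Nt$. It depends only on multipliers within $\rho$-distance $n+1$ of $x$. Choose $t>0$ small in terms of $N_0$, $n$ and $L$, and independent of $A$. By the local lemma, we can fix the multipliers so that no $\mathcal E_x$ occurs.

\smallskip\noindent
\emph{Step 5: Lower bounds.} Adjacent free edges have conductances of ratio at most $\Theta^C$, and $t\ge1/A$. Thus \eqref{eq:error} gives, for any two edges $g,h$ at a free vertex $x$,
\begin{equation}\label{eq:transfer}
\ell_U(h)\ge\Theta^{-C}\ell_U(g)-\Theta^{CN_0-n}\bar\ell(x).
\end{equation}
Let $g$ be a free edge at a pin $y$. Take a cycle as in (G3) through $g$ and an edge of $\Sigma$ at $y$, and follow it from $y$ through $g$ to the next pin. This pin is not $y$, so by Lemma \ref{lem:skeleton}(e) one of the edges traversed has $\ell_U\ge\Theta^{-C}\delta_0(y)$. For $n$ large, \eqref{eq:transfer} yields
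\begin{equation}\label{eq:pin}
\ell_U(g)\ge\Theta^{-C}\delta_0(y).
\end{equation}
Applying \eqref{eq:transfer} along tree edges, we get $\ell_U(g)\ge\Theta^{-CN_0}\bar\ell(x)$ for every free edge $g$ at a vertex $x$. These conclusions hold once $n\geq CN_0$, with constants independent of $n$. We fix $n$ to be a large enough multiple of $N_0$. Then the error \eqref{eq:error} is less than $1/A$ times the increment of every free edge in the ball concerned.

Consequently $i$ vanishes on no free edge, and the inequalities of Step 4 hold for $i$ up to a factor $2$. The first kind shows that $\ell_U$ and $|i|$ have ratios at most $\Theta^C$ at each free vertex. At a pin $y$, \eqref{eq:upper} and \eqref{eq:pin} show that on free edges $\ell_U$ and $|i|$ are within a factor $\Theta^C$ of $\delta_0(y)$ and $f_0(y)$, respectively.

\smallskip\noindent
\emph{Step 6: The flow.} For a cross edge $g$ from $x$ to $y$, consider the path from $\pi(x)$ to $x$ along tree edges, then across $g$, then to $\pi(y)$ along tree edges. Close it up by the path in $\Sigma$ from Lemma \ref{lem:skeleton}(d). Let $\zeta_g$ be $i(g)$ times the resulting circulation, and define
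\[f'=f_0+\sum_g\zeta_g.\]
On the free edges $\sum\zeta_g=i$, since the two flows agree on cross edges and have zero divergence at free vertices. Each edge lies in the support of at most $N$ of the $\zeta_g$.

Take $x$ to be an endpoint of $g$ of largest depth. On the closing path, $f_0\ge\Theta^{-2(j(x)+1)}f_0(\pi(x))$. Together with \eqref{eq:upper}, this gives $|f'/f_0-1|\le N\Theta^{-15}$ on $\Sigma$. If a tree edge $h$ is in the support of $\zeta_g$, then $(g,h)$ is a pair of the second kind, so $|i(g)|\le N|i(h)|$. Thus $(U,f')$ is a network and (a) and (b) hold. Property (c) follows from \eqref{eq:upper}.

For (d), take $t=H_0(x)$ if $x$ is a pin, and $t=U_x(x)$ otherwise. In the latter case $t$ is the expected boundary value for the random walk started at $x$. With probability at least $1-N/\Lambda$ the walk follows the tree edges to $\pi(x)$. The bound on $|U(x)-t|$ was obtained in Step 5.
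\end{proof}

\subsection{Proof of Proposition \ref{prop:refine}}
Apply Lemma \ref{lem:perturb} to $(U,f')$, declaring vertices close if their distance is at most $Dr'$, and keeping the roots fixed. This is allowed. Indeed, if $a',b'$ are close, then $d(a,b)\le Dr$, and so
\[|H(a)-H(b)|\ge K^{-1}\min\{\delta(a),\delta(b)\}\ge\min\{\delta_U(a'),\delta_U(b')\}\]
by Lemma \ref{lem:skeleton}(a). Call the resulting height $H'$. By Lemma \ref{lem:extend}(a), the network $(H',f')$ is $A^{C}$-regular, where $C$ does not depend on $\kappa$, $m$ or $R$. We may therefore take $\kappa$ to be an integer at least $2C$.

Conclusions (i), (iii) and the first part of (ii) follow from Lemma \ref{lem:skeleton}(a) and Lemma \ref{lem:extend}(b). For the rest of (ii), suppose that $g$ is not a bridge. By Lemma \ref{lem:extend}(b) and (c), there are $j\ge0$ and an edge $g_0$ of $\Sigma$, not a bridge, with $\rho(g,g_0)\le j$ and $\mu'(g)\le2A^{-j}\mu_0(g_0)$. Apply Lemma \ref{lem:skeleton}(c) to $g_0$, obtaining an edge $e$. If the first alternative holds and $j\le m$, then $x_e$ is the marker nearest to $g$ and we are done. Otherwise $\mu'(g)\le NA^{-m/3-j/2}\mu(e)$. By \eqref{eq:coarse}, replacing $e$ by an edge with nearest marker costs a factor of at most $K^{C(1+j/R)}$. Since $m$ and $R$ are large compared with $\kappa$, the claim follows.

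For (iv), suppose that $x$ is not the sink, and let $g=xx_1$ be an outgoing edge. Let $t_1$ be given by Lemma \ref{lem:extend}(d) for $x_1$. Then
\[H'(x)\le U(x)+\ell_U(g)/A\le U(x_1)-\ell_U(g)/A\le t_1.\]
By Lemma \ref{lem:skeleton}(b), $t_1\le\max I_x$ if $N$ is large enough. The sink is a root, so the same bound holds there. The lower bound is symmetric, and thus $H'(x)\in I_x$. Applying this to the neighbors of $x$ and increasing $N$, we also get $\delta_U(x)\le2|I_x|$. The second part of (iv) now follows from Lemma \ref{lem:extend}(d) and Lemma \ref{lem:skeleton}(b). \qed

\section{The limiting metric}\label{sec:metric}

\subsection{The sequence of networks}
Fix $\kappa,R,N$ as in Proposition \ref{prop:refine}, and let $D=100N$. We use two further parameters. The large number $A_*$ is chosen in Section \ref{sec:measure}, in terms of the data and $p$. The integer $P$ is chosen in Lemma \ref{lem:chain}, in terms of the data and $A_*$.

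The $2$-connected graph $G(\sigma\diam X)$ has an $st$-numbering \cite{LEC}. This is an injective function for which every vertex other than two chosen adjacent ones has a lower and a higher neighbor. Averaging increasing paths through all edges gives a network, which is $K$-regular for some $K$. Apply Proposition \ref{prop:refine} with $A=A_*^{2^n},A_*^{2^{n-1}},\dots,A_*$, for $n$ large. We get an $A_*^{\kappa/2}$-regular network on some $G(r_0)$.

From there we continue periodically. Put $r_k=R^{-k}r_0$ and $G(r_k)=(V_k,E_k)$. To pass from level $k$ to level $k+1$, apply the proposition with
\[A_k=A_*^{2^{P-1-i}},\qquad\text{where }k\equiv i\pmod P,\quad0\le i<P.\]
This gives $K_k$-regular networks $(H_k,f_k)$, with $K_0=A_*^{\kappa/2}$ and $K_{k+1}=A_k^{\kappa/2}\le A_{k+1}^\kappa$. We omit the level from $\ell(e)$, $f(e)$ and $\mu(e)$. The iterated roots of $v\in V_k$ converge to a point $z_v$ with $d(v,z_v)\le2Lr_{k+1}$.

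For $x\in X$, let $e_k(x)\in E_k$ be an edge with nearest marker, and let $\ell_k(x)=\ell(e_k(x))$. If $d(x,y)\le sr_k$, then $\ell_k(x)$ and $\ell_k(y)$ are comparable, with a constant depending only on the data, $s$ and $K_k$. Using a bridge near $x$, we see that $\ell_{k+1}(x)$ and $\ell_k(x)$ are comparable, with a constant depending only on the data, $K_k$ and $K_{k+1}$. The same statements hold for $\mu(e_k(x))$. In what follows, the constants in $\lesssim$ and $\simeq$ may depend on all fixed parameters, but not on points, levels or functions.

\begin{lemm}\label{lem:H}
There is a continuous function $H\colon X\to\R$ with $H(z_v)=H_k(v)$ for all $k$ and $v\in V_k$. Set $\omega(x,t)=\osc_{\overline B(x,t)}H$. For $s\ge8L$, the quantities $\omega(x,sr_k)$ and $\ell_k(x)$ are comparable, with a constant depending only on the data, $s$ and $K_k$. Moreover, there is $\theta<1$ such that
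\begin{equation}\label{eq:decay}
\ell_j(x)\lesssim\theta^{j-k}\ell_k(x)\quad\text{for }j\ge k.
\end{equation}
\end{lemm}

\begin{proof}
Let $J_k(x)$ be the smallest interval containing $H_k(V_k\cap B(x,4Nr_k))$, so that $|J_k(x)|\simeq\ell_k(x)$. By (iv), $J_{k+1}(x)$ lies between the extreme values of $H_k$ on $V_k\cap B(x,2Nr_k)$. For large $k$, this ball does not contain both the source and the sink. Then one of the two extreme values is surpassed at an adjacent vertex, by an amount comparable to $\ell_k(x)$. Hence the intervals $J_k(x)$ are nested and $|J_{k+1}(x)|\le\theta|J_k(x)|$ for large $k$. This proves \eqref{eq:decay}.

Let $H(x)$ be the common point of the intervals $J_k(x)$. Then $H(z_v)=H_k(v)$ by (i). The values of $H$ on $\overline B(x,sr_k)$ lie between values of $H_k$ on $B(x,(s+4N)r_k)$. This gives continuity and the upper bound for $\omega$. For the lower bound, use the points $z_a,z_b$, where $e_k(x)=ab$.
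\end{proof}

In particular, for some $\alpha>0$ and all $0<s\le1$ and $0<t\le\diam X$,
\begin{equation}\label{eq:omega}
\omega(x,2t)\lesssim\omega(x,t),\qquad\omega(x,st)\lesssim s^\alpha\omega(x,t).
\end{equation}

\subsection{The lower bound for chains}
Define
\[q(x,y)=\omega(x,d(x,y))+\omega(y,d(x,y)),\qquad d'(x,y)=\inf\sum_{i=1}^nq(y_{i-1},y_i),\]
where the infimum is over all finite chains from $y_0=x$ to $y_n=y$.

\begin{lemm}\label{lem:chain}
If $P$ is sufficiently large, then $d'(x,y)\simeq\omega(x,d(x,y))$.
\end{lemm}

\begin{proof}
The upper bound follows from \eqref{eq:omega}. Let $M=20N$. For the lower bound it is enough to find $c_0>0$ with the following property. If $k$ is a multiple of $P$, then every chain from $x$ that leaves $B(x,Mr_k)$ has $q$-length at least $c_0\,\omega(x,Mr_k)$.

\smallskip\noindent
\emph{Step 1: Choice of $P$.} For such $k$ we have $K_k=A_*^{\kappa/2}$. By regularity and Lemma \ref{lem:H}, the values of $H_k$ at distinct vertices in $B(x,2Mr_k)$ differ by at least $6\beta$, where
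\[\beta=c_1\,\omega(x,Mr_k)\]
and $c_1>0$ depends only on the data and $A_*$.

Let $j=k+P-n_1$, where $n_1<P$, and let $v\in V_j\cap B(x,(M+N)r_k)$. Iterating (iv), we find $a\in V_k$ with $d(a,v)\le2Nr_k$ and
\[|H_j(v)-H_k(a)|\le\omega(x,3Mr_k)\sum_{i=k}^{j-1}\frac N{A_i}\le2NA_*^{-2^{n_1}}\omega(x,3Mr_k).\]
Fix $n_1$, depending only on the data and $A_*$, so that the right side is at most $\beta$.

The constants $K_j,\dots,K_{k+P}$ are bounded in terms of $A_*$, $\kappa$ and $n_1$. So there is $c_2>0$, \emph{independent of $P$}, with
\[\omega(y,Mr_{k+P})\ge c_2\,\omega(y,Mr_j)\quad\text{for all }y.\]
Choose $P>n_1$ so large that $c_1c_2\big(R^P/(M+1)-1\big)\ge2$.

\smallskip\noindent
\emph{Step 2: Induction on the number of steps.} We may assume that only the last point of the chain lies outside $B(x,Mr_k)$. If some step has $d$-length at least $r_{k+P}$, the claim holds for small $c_0$ by \eqref{eq:omega}. This covers chains with one step. If $|H(y)-H(x)|\ge\beta$ at some point $y$ of the chain, the claim holds with $c_0\le c_1$, since $q$ dominates the differences of $H$.

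Suppose that neither occurs. At most one vertex $a_0\in V_k\cap B(x,2Mr_k)$ satisfies $|H_k(a_0)-H(x)|<3\beta$. The chain has diameter at least $20Nr_k$. So it has a subchain that avoids $B(a_0,3Nr_k)$ and whose endpoints are at distance at least $r_k$. Let $y$ be a point of this subchain and let $v\in V_j$ be a nearest vertex. The vertex $a$ associated with $v$ in Step 1 is not $a_0$. Therefore
\[|H(z_v)-H(y)|\ge3\beta-\beta-\beta=\beta.\]
Hence $\omega(y,Mr_j)\ge\beta$, and so $\omega(y,Mr_{k+P})\ge c_2\beta$.

The subchain contains at least $R^P/(M+1)-1$ non-overlapping shorter chains, each starting at such a point $y$ and leaving $B(y,Mr_{k+P})$. By the induction hypothesis, each has $q$-length at least $c_0c_2\beta$. By the choice of $P$, their total length is at least $c_0\,\omega(x,Mr_k)$.
\end{proof}

By Lemma \ref{lem:chain} and \eqref{eq:omega}, $d'$ is a metric and the identity map $(X,d)\to(X,d')$ is quasisymmetric. The function $H$ is $1$-Lipschitz for $d'$, and the $d'$-diameter of $B(x,r_k)$ is comparable to $\ell_k(x)$.

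\section{The measure and the Poincar\'e inequality}\label{sec:measure}

In this section, $N_1$ denotes constants that depend only on the data, and not on $A_*$ or $P$. We put $\eta=N/A_*$, so that Proposition \ref{prop:refine} applies with this value of $\eta$ at every level.

\subsection{The measure}
Let $u$ be Lipschitz with respect to $d'$. For an edge $e$ from $a$ to $b$, define the \emph{slope}
\[s(e)=\frac{u(z_b)-u(z_a)}{\ell(e)}.\]
Since $d'(z_a,z_b)\lesssim\ell(e)$, the slope is bounded by a constant times the Lipschitz constant of $u$ on $B(x_e,4Lr_k)$, where $e\in E_k$. Let $\nu_k^u$ be the signed measure that gives the mass $\mu(e)s(e)$ to the marker $x_e$, for each $e\in E_k$. For $u=H$ all slopes equal $1$, and the total mass of $\nu_k^H$ does not depend on $k$.

\begin{lemm}\label{lem:step}
For every continuous function $\chi$ on $X$,
\[|\nu^u_{j+1}(\chi)-\nu^u_j(\chi)|\le N_1\sum_{g\in E_{j+1}}\mu(g)|s(g)|\,\osc_{B(x_g,N_1r_j)}\chi.\]
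\end{lemm}

\begin{proof}
Write $\Delta_g=\ell(g)s(g)$ for the increment of $u$. Since a vertex and its root have the same limit point, $\sum_g\Pi_e(g)\Delta_g=\Delta_e$. For a circulation, $\sum_g\zeta(g)\Delta_g=0$. Choose a marker $x_\zeta$ of an edge in the support of each $\zeta$ in (iii). The difference on the left then equals
\[\sum_{e,g}f(e)\Pi_e(g)\big(\chi(x_g)-\chi(x_e)\big)\Delta_g+\sum_{\zeta,g}\zeta(g)\big(\chi(x_g)-\chi(x_\zeta)\big)\Delta_g.\]
Each edge $g$ lies on at most $N_1$ of the paths $\Pi_e$, so the bounds in (ii) and (iii) give the claim.
\end{proof}

Taking $\chi$ to be $d$-Lipschitz, we see that $\nu_k^u$ converges weakly to a signed measure $\nu^u$. We define $\mu=\nu^H$. The bound on the slopes shows that
\begin{equation}\label{eq:Du}
\nu^u=Du\,\mu,\qquad\text{where }|Du|\lesssim\Lip_au\quad\mu\text{-almost everywhere.}
\end{equation}
Here $\Lip_a$ refers to $d'$. The function $Du$ is linear in $u$, and $DH=1$.

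Call $g\in E_{k+1}$ a \emph{child} of an edge $e\in E_k$ whose marker is nearest to $g$, making one choice for each $g$. The bridge $e'$ is a child of $e$. The markers of all descendants of $e$ lie within $10Lr_k$ of $x_e$. By (ii), the children of $e$ other than $e'$ have total mass at most $N_1\eta\mu(e)$. We take $A_*$ so large that all children together have mass at most $2\mu(e)$.

For $e\in E_k$, let $\chi_e\colon X\to[0,1]$ be a $20/(\sigma r_k)$-Lipschitz function for $d$ that equals $1$ on $B(x_e,\sigma r_k/20)$ and vanishes outside $B(x_e,\sigma r_k/10)$. These functions have disjoint supports for fixed $k$. The next lemma shows that the slope of $e$ is almost an average of $Du$.

\begin{lemm}\label{lem:edge}
For each $e\in E_k$ there are weights $w(g)\ge0$ on the edges $g\in E_j$, $j>k$, that vanish unless $d(x_g,x_e)\le N_1r_k$ and satisfy
\[w(g)\le N_12^{k-j}\mu(g),\qquad\sum_{g\in E_j}w(g)\le N_1\eta\,2^{k-j}\mu(e),\]
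such that for every $u$,
\[|\nu^u(\chi_e)-\mu(e)s(e)|\le\sum_{j>k}\sum_{g\in E_j}w(g)|s(g)|.\]
\end{lemm}

\begin{proof}
Fix $n_0\geq1$, depending only on the data, so that the radius in Lemma \ref{lem:step} is at most $\sigma r_k/40$ whenever $j\ge k+n_0$. Let $e_0=e$ and $e_{i+1}=e_i'$. We collect the weights from three estimates.

First, for $i<n_0$, summing the increments of $u$ along $\Pi_{e_i}$ gives
\[|\mu(e_i)s(e_i)-\mu(e_{i+1})s(e_{i+1})|\le2\eta\mu(e_{i+1})|s(e_{i+1})|+\sum_{g\in\Pi_{e_i}\setminus\{e_{i+1}\}}f(e_i)\ell(g)|s(g)|.\]
By (iii), $f(e_i)\ell(g)$ is at most $N\mu(g)$ and at most $\eta\mu(e_i)$. So these weights are of the required size.

Next, recall that $R\ge1000L/\sigma$. Hence every edge of level greater than $k$ with marker in $B(x_e,\sigma r_k/8)$ is a descendant of $e$. Also, $e_1$ and its descendants have markers in $B(x_e,\sigma r_k/40)$. Let $\mathcal L$ be the set of descendants of $e$ at level $k+n_0$ other than $e_{n_0}$. Its total mass is at most $N_1\eta\mu(e)$, and
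\[|\nu^u_{k+n_0}(\chi_e)-\mu(e_{n_0})s(e_{n_0})|\le\sum_{g\in\mathcal L}\mu(g)|s(g)|.\]

Finally, apply Lemma \ref{lem:step} to $\chi_e$ for $j\ge k+n_0$. The oscillation that appears there is at most $N_1R^{k-j}$. It vanishes unless $g$ is a descendant of $e$ but not of $e_1$, in which case $g$ descends from $\mathcal L$. The total mass of such $g\in E_{j+1}$ is at most $N_1\eta\,2^{j-k}\mu(e)$. Since $R\ge4$, these weights are also of the required size.
\end{proof}

\begin{lemm}\label{lem:doubling}
If $A_*$ is sufficiently large, then $\mu(B(x,r_k))\simeq\mu(e_k(x))$, and $\mu$ is doubling for $d$ and for $d'$.
\end{lemm}

\begin{proof}
Lemma \ref{lem:edge} with $u=H$ gives $|\mu(\chi_e)-\mu(e)|\le N_1\eta\mu(e)$. Thus $\mu(\chi_e)\ge\mu(e)/2$ for large $A_*$. Applying this a bounded number of levels after $k$ gives the lower bound.

For the upper bound, let $\chi$ be a $1/r_k$-Lipschitz cutoff that equals $1$ on $B(x,r_k)$ and vanishes outside $B(x,2r_k)$. For $j\ge k$, the edges of $E_j$ with markers in $B(x,N_1r_k)$ have total mass $\lesssim2^{j-k}\mu(e_k(x))$. By Lemma \ref{lem:step},
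\[\mu(\chi)\lesssim\mu(e_k(x))\sum_{j\ge k}R^{k-j}2^{j-k}\lesssim\mu(e_k(x)).\]
The masses $\mu(e_k(x))$ are comparable at consecutive levels, so $\mu$ is doubling for $d$. This property is preserved by quasisymmetric maps.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $t\geq1$ with $tr_0>\diam X$. Let $B=B(x,tr_k)$, and let $u$ be $d'$-Lipschitz. Let $\tau\ge t$ be a large constant depending only on the data and $t$.

\smallskip\noindent
\emph{Step 1: The discrete energies.} Define $\tau_k=2\tau r_k$ and $\tau_{j+1}=\tau_j+N_1r_j$, and let $B^*=B(x,\sup_j\tau_j)$. The radius of $B^*$ is comparable to $r_k$. For $j\ge k$ set
\[S_j=\sum_{e\in E_j,\ x_e\in B(x,\tau_j)}\mu(e)|s(e)|^p.\]
The slopes and the total masses are bounded, so $\sup_jS_j<\infty$.

Let $e\in E_j$. By H\"older's inequality and Lemma \ref{lem:doubling},
\[|\nu^u(\chi_e)|^p\lesssim\mu(e)^{p-1}\int\chi_e|Du|^p\,d\mu.\]
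By H\"older's inequality and Lemma \ref{lem:edge},
\[\Big(\sum_gw(g)|s(g)|\Big)^p\le\big(N_1\eta\mu(e)\big)^{p-1}N_1\sum_{i>j}2^{j-i}\sum_{\substack{g\in E_i\\ d(x_g,x_e)\le N_1r_j}}\mu(g)|s(g)|^p.\]
We add these bounds, divide by $\mu(e)^{p-1}$, and sum over the edges $e$ counted in $S_j$. The markers of level $j$ are $\sigma r_j/2$-separated, so each $g$ occurs for at most $N_1$ edges $e$. We obtain
\[S_j\le C'\int_{B^*}|Du|^p\,d\mu+(2N_1)^p\eta^{p-1}\sum_{i>j}2^{j-i}S_i,\]
with $C'$ independent of $x,k,j,u$. Now fix $A_*$, in terms of the data and $p$, so large that all earlier requirements hold and $(2N_1)^p\eta^{p-1}\le1/2$. Taking the supremum over $j$ gives
\begin{equation}\label{eq:energy}
\sup_{j\ge k}S_j\lesssim\int_{B^*}|Du|^p\,d\mu.
\end{equation}

\smallskip\noindent
\emph{Step 2: The Poincar\'e inequality.} For $y\in X$ let $u_j(y)=u(z_v)$, where $v\in V_j$ is a nearest vertex to $y$, chosen measurably. Then $u_j\to u$ uniformly. By (G2) and (i), if $\tau$ is large enough, then
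\[|u_j(y)-u_{j-1}(y)|\le\sum_{g\in E_j,\ d(x_g,y)<\tau r_j}\ell(g)|s(g)|\]
for $j>k$. For $y\in B$, the same bound with $j=k$ holds for $|u_k(y)-u_k(x)|$. We sum over $j$ and integrate over $B$. By Lemma \ref{lem:doubling} and \eqref{eq:decay},
\[\int_B|u-u_k(x)|\,d\mu\lesssim\ell_k(x)\sum_{j\ge k}\theta^{j-k}\sum_{g\in E_j,\ x_g\in B(x,2\tau r_k)}\mu(g)|s(g)|.\]
Since $\mu(g)\le2\mu(\chi_g)$, the edges in each inner sum have total mass $\lesssim\mu(B)$. H\"older's inequality and \eqref{eq:energy} now give
\begin{equation}\label{eq:final}
\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\lesssim\ell_k(x)\Big(\frac1{\mu(B^*)}\int_{B^*}|Du|^p\,d\mu\Big)^{1/p}.
\end{equation}

Every $d'$-ball of radius $s\le\diam_{d'}X$ lies in such a ball $B$ with the same center and with $\ell_k(x)\simeq s$. The ball $B^*$ lies in a concentric $d'$-ball of radius comparable to $s$. By \eqref{eq:Du} and Theorem \ref{thm:cited}, the space $(X,d',\mu)$ supports a $p$-Poincar\'e inequality and $d'$ is bi-Lipschitz equivalent to a geodesic metric. We replace $d'$ by that metric, which affects only the constants above. This proves (1) and (2).

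\smallskip\noindent
\emph{Step 3: Differentiability.} Let $x$ be an $L^p$-Lebesgue point of $Du$, and put $v=u-Du(x)H$. Then $Dv=Du-Du(x)$. By \eqref{eq:final}, the mean oscillation of $v$ on the $d'$-ball of radius $s$ about $x$ is $o(s)$. Since $v$ is Lipschitz and $\mu$ is doubling, its oscillation on the ball of radius $s/2$ is also $o(s)$. This is the expansion in (3). The coefficient is unique because the oscillation of $H$ on a $d'$-ball of radius $s$ is comparable to $s$. \qed

\subsection{Proofs of Corollaries \ref{cor:sphere} and \ref{cor:heat}}
Recall that $X$ is \emph{linearly locally connected} if, for some $\lambda$, any two points in $B(x,s)$ are joined by a continuum in $B(x,\lambda s)$, and any two points outside $B(x,s)$ are joined by a continuum outside $B(x,s/\lambda)$.

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The space is linearly connected. Two points of $\overline B(x,2s)\setminus B(x,s)$ are separated neither by $\overline B(x,s/(2\lambda))$ nor by $X\setminus B(x,3\lambda s)$. These closed sets are disjoint and $H_1(\mathbb S^n)=0$. By the Mayer--Vietoris sequence, their union does not separate the two points. So $X$ is annularly linearly connected.
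\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heat}]
In a PI space, the minimal weak upper gradient of a Lipschitz function equals its pointwise Lipschitz constant almost everywhere \cite{Ch}. By (3), this is $|Du|$ times the pointwise Lipschitz constant of $H$, which is comparable to $1$. Thus the energy defined by minimal weak upper gradients is quadratic. It is a strongly local regular Dirichlet form whose intrinsic metric is bi-Lipschitz equivalent to $d'$; see \cite{KZ}. For such forms, doubling and the $2$-Poincar\'e inequality imply two-sided Gaussian bounds \cite{Stu}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Linear connectivity is not sufficient]\label{ex:vicsek}
Let $X$ be the Vicsek set, obtained from a square by repeatedly keeping the central ninth and the four corner ninths. It is doubling and linearly connected. Every arc in $X$, apart from its endpoints, lies in a fixed countable union $Y$ of straight segments. Each of these segments is porous in $X$, and porosity is preserved by quasisymmetric maps. Hence $\mu(Y)=0$ for every doubling measure $\mu$ and every metric $d'$ as in (1). The function equal to $\infty$ on $Y$ and to $0$ elsewhere is an upper gradient of every function. So no Poincar\'e inequality holds.
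\end{example}

\begin{example}[The measure need not be Ahlfors regular]\label{ex:regular}
Let $X$ be a doubling, linearly locally connected $2$-sphere that is not quasisymmetric to the round one, such as the visual sphere of an obstructed expanding Thurston map without periodic critical points \cite{BM2}. Take $p\le2$, and suppose that $\mu$ is Ahlfors $Q$-regular for $d'$. Then $Q\ge2\geq p$, so $(X,d')$ is $Q$-Loewner \cite{HK}. By \cite[Thm.~1.2]{BK}, it is quasisymmetric to the round sphere, a contradiction.
\end{example}

\end{document}
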